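\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newtheorem*{cond}{Condition}
\numberwithin{equation}{section}

\newcommand{\mo}{\mathcal{O}}
\newcommand{\mk}{\mathcal{K}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}
\title{Strange duality in every rank on arbitrary rational surfaces.}
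\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Le Potier's strange duality on an arbitrary smooth rational surface, between sheaves of rank $r\geq2$ with $c_1=0$ and any $c_2\geq r$, and the main component of the moduli space of 1-dimensional sheaves with determinant $L$ and Euler characteristic 0, provided that $L$ is sufficiently positive. The bound is of Fujita type and depends on neither the surface nor $c_2$: one may take $L=rK+mB$, with $B$ ample, $K.B<0$ and $m\geq 3r+3$. On $\p^2$ the theorem applies in all ranks to every degree $d\geq3$. We invert the duality map for large $c_2$ by a residue pairing on derived Quot schemes, and then descend to every $c_2$ by a vanishing theorem on blow-ups. In rank 2 the residue pairing works directly for every $c_2$.
\end{abstract}
\maketitle

\section{Introduction.}
We work over $\mathbb{C}$. Throughout, $X$ is a smooth projective rational surface and $K$ is its canonical divisor. An ample $\mathbb{Q}$-divisor $H$ is \emph{admissible} if $K.H<0$. Every rational surface has admissible polarizations. We fix an integer $r\geq2$ and a divisor class $L$ such that

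\medskip
$(\bigstar)$ \emph{$L^2>0$, $K.L<0$, and $|L|$ contains a smooth connected curve.}
\medskip

In the Grothendieck group $K(X)$, let $c^r_n=r[\mo_X]-n[\mo_x]$, and let $u_L$ be the class with rank 0, determinant $L$ and Euler characteristic 0. For $n\geq r$, let $W(r,0,n)$ be the moduli space of semistable sheaves of class $c^r_n$ for a general admissible polarization. Let $M(L,0)$ be the moduli space for $u_L$. These spaces carry determinant line bundles $\lambda(L)$ and $\Theta^r(n)$. The divisor of pairs $(E,F)$ with $H^0(E\otimes F)\neq0$ defines a linear map
\begin{equation}\label{sd}
SD_n:H^0(W(r,0,n),\lambda(L))^{\vee}\to H^0(M(L,0),\Theta^r(n)).
\end{equation}
Le Potier's strange duality conjecture, in the form studied by Yuan \cite{Y1}, asks whether $SD_n$ is an isomorphism.

On an arbitrary rational surface $M(L,0)$ is not known to be irreducible. The sheaves with integral support form a smooth irreducible open subset $M^{int}(L,0)$. We write $M^{main}(L,0)$ for its reduced closure. This is all of $M(L,0)$ when, for example, $-K$ is nef.

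The analogous duality on curves was proved by Belkale \cite{Bel} for generic curves and by Marian and Oprea \cite{MO} in general. For surfaces we prove the following.

\begin{theorem}[Corollary \ref{fujita}]\label{intro1}
Let $X$ be any smooth projective rational surface, $B$ an ample divisor with $K.B<0$, and $L=rK+mB$ with $r\geq2$ and $m\geq 3r+3$. Then for every $n\geq r$ the strange duality map
\[H^0(W(r,0,n),\lambda(L))^{\vee}\to H^0(M^{main}(L,0),\Theta^r(n))\]
is an isomorphism.
\end{theorem}

This is a case of Theorem \ref{main}, whose main hypothesis is a bound on a Seshadri constant of $L-rK$. On $\p^2$ the hypotheses of that theorem hold in all ranks for every degree $d\geq 3$ (Corollary \ref{plane}). In rank 2 the positivity of $L-rK$ can be dropped.

\begin{theorem}[Corollary \ref{two}]\label{intro2}
Let $r=2$ and let $L$ satisfy $(\bigstar)$. If the stack of semistable sheaves of class $u_L$ is irreducible, then (\ref{sd}) is an isomorphism for every $n\geq2$.
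\end{theorem}

Our starting point is \cite{Y1}, which treats $r=n=2$ under a list of conditions and verifies them for many classes on Hirzebruch surfaces. Danila \cite{Da}, Abe \cite{Abe}, G\"ottsche and Yuan \cite{GY} and Yuan \cite{Y2} obtained cases on $\p^2$ and on Hirzebruch surfaces in which the curves in $|L|$ have small genus. The strongest earlier result that we know in higher rank is \cite{Y3}. It shows that on $\p^2$ the map $SD_n$ is always injective, and is bijective if $n\leq r+1$ or $d\leq3$. Its proof uses the Kronecker quiver. Theorem \ref{intro1} allows any Picard number and any position of the blown-up points, and it needs no anticanonical curve.

The proof has two parts. In the first we construct an inverse to $SD_n$. Let $V$ be a torsion-free sheaf of class $c^r_n+u_L$. If the scheme of subsheaves $E\subset V$ of class $c^r_n$ is finite and reduced, the candidate for the inverse is the bilinear form
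\begin{equation}\label{residue}
\langle s,t\rangle_V=\sum_{E\subset V}\frac{s(E)\,t(V/E)}{\theta(E,V/E)},
\end{equation}
where $\theta$ is the theta section. We define this form for Quot schemes of any dimension, show that it does not change when $V$ moves, and deduce that it inverts $SD_n$. Finite Quot schemes were used on curves in \cite{Bel,MO} and on surfaces in \cite{BGJ,GL} to bound the rank of the duality map from below. There the number of points must be compared with a Verlinde number, whereas our argument computes neither. Our key lemma says that $\theta$ is a Bezoutian, and it is a derived version of the construction of Scheja and Storch \cite{SS}. This part works for $n\gg0$, and for all $n$ if $r=2$.

In the second part we lower $n$. As in \cite{Abe,Y1}, we restrict sections to loci of non locally free sheaves and compare exact sequences on the two sides. The exactness comes from Kawamata--Viehweg vanishing on the moduli spaces of two blow-ups of $X$. We do not know whether $(\bigstar)$ alone is sufficient, and we make no claim about further components of $M(L,0)$.

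In \S\ref{pre} we collect facts on determinant line bundles and moduli stacks. The inverse is constructed in \S\ref{ssquot} under two conditions, which are checked in \S\ref{sscond}. The descent and the main theorem are in \S\ref{ssrho}, and the applications in \S\ref{ssapp}.

\medskip
\noindent\emph{Notations.}
\begin{itemize}
\item $\chi(G,G')=\sum(-1)^i\dim\Ext^i(G,G')$.
\item $\mu(G)=c_1(G).H/\rk G$, and $\mu_{max}(G)$ is the largest slope of a subsheaf.
\item Supports of 1-dimensional sheaves are Fitting supports, and $\pi:M(L,0)\to|L|$ is the support map.
\end{itemize}

\section{Preliminaries.}\label{pre}
We use the derived moduli stacks of coherent sheaves on $X$ \cite{STV}, and Grothendieck duality for derived schemes \cite{GR}. The tangent complex at a sheaf $G$ is $\RHom(G,G)[1]$, so these stacks are quasi-smooth of virtual dimension $-\chi(G,G)$. An open substack whose dimension equals the virtual dimension is an ordinary stack and a local complete intersection.

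Let $\fM^{int}$ be the stack of pure sheaves of class $u_L$ with integral support. It is smooth of dimension $L^2$ because $K.L<0$. Line bundles on smooth curves are dense in it by \cite{AIK}, so it is irreducible.

\subsection{Determinant line bundles and the theta section.}
For a divisor class $D$, let $u_D$ be the class with rank 0, determinant $D$ and Euler characteristic 0. On families of sheaves $E$ of class $c^r_n$ and $F$ of class $u_L$ put
\[\lambda(D)=\det\RHom(E,u_D)^{-1},\qquad\Theta^r(n)=\det\RHom(c^r_n,F)^{-1}.\]
Then $\lambda$ is additive in $D$, and $\Theta^r(n+1)=\Theta^r(n)\otimes\pi^*\mo(1)$ on $M(L,0)$.

Since $X$ has a full exceptional collection, the structure sheaf of the diagonal is an iterated cone of exterior products of vector bundles. Taking determinants, we get for any two families $G,G'$ an isomorphism
\begin{equation}\label{split}
\det\RHom(G,G')\cong\det\RHom(G,[G'])\boxtimes\det\RHom([G],G')
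\end{equation}
on the product of their bases.

If $E$ is torsion-free and $F$ is a torsion sheaf, then $\Ext^2(E,F)=\Hom(F,E(K))^\vee=0$. So for our two classes $\RHom(E,F)$ is locally a map between vector bundles of equal rank. Its determinant is a section $\theta$ of $\lambda(L)\boxtimes\Theta^r(n)$. This section exists over derived bases too, since it is pulled back from the smooth stack of perfect complexes of amplitude $[0,1]$ and rank 0. It requires neither stability nor purity of $F$.

For pure $F$, Serre duality gives $\Hom(E,F)^\vee=H^1(E\otimes\mathcal{E}xt^1(F,K))$. Hence $\theta$ defines the map (\ref{sd}), up to the involution $F\mapsto\mathcal{E}xt^1(F,K)$ of $M(L,0)$. From now on we ignore this involution.

\subsection{Removing unstable strata.}
Let $\fU$ be an open substack of finite type of a derived stack of sheaves. A \emph{stratum} of $\fU$ is a derived stack $\fS$ of filtered sheaves, with graded pieces varying in prescribed open substacks, such that $\fS\to\fU$ is a closed immersion. We shall use the Harder--Narasimhan strata for Gieseker stability \cite{Ni}, and the strata defined by the maximal 0-dimensional subsheaf. They are removed one at a time, beginning with the most unstable.

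\begin{lemma}[Halpern-Leistner]\label{quant}
Let $\fS$ be a stratum of $\fU$ and $\Lambda$ a line bundle on $\fU$. Choose one step $G'\subset G$ of the filtration and put $G''=G/G'$. Let $w$ be the weight of the scalar automorphisms of $G''$ on the fiber of $\Lambda$ at $G'\oplus G''$. If $w-\chi(G',G'')>0$, then
\[R\Gamma(\fU,\Lambda)\xrightarrow{\cong}R\Gamma(\fU\setminus\fS,\Lambda).\]
\end{lemma}
\begin{proof}
This is a case of the quantization theorem for quasi-smooth stacks, see \cite[Proposition 2.1.3]{HL1} and \cite[Proposition 2.2]{HL2}. We recall the weights. Let $\mathbb{G}_m$ act on the graded pieces with weights increasing from the first subsheaf to the last quotient. The normal complex $N$ of $\fS$ is built from the complexes $\RHom(gr_i,gr_j)[1]$ with $i<j$, and has positive weights. Functions on $\fS$ have non-negative weights. The local cohomology of $\Lambda$ along $\fS$ is filtered by shifts of $\operatorname{Sym}^kN\otimes\det N\otimes\Lambda$, so it vanishes if $\det N\otimes\Lambda$ has positive weight. That weight is the sum, over all steps, of $w-\chi(G',G'')$ multiplied by the jump of the weights at that step. It is positive once the jump at the chosen step is large.
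\end{proof}

For our line bundles the weights are
\begin{equation}\label{weights}
w=c_1(G').D\ \text{ for }\lambda(D),\qquad w=r\chi(G')\ \text{ for }\Theta^r(n).
\end{equation}

\subsection{Some basic properties of $\fW(n)$.}
For $H$ admissible, let $\fW(n)=\fW_H(n)$ be the stack of $\mu$-semistable torsion-free sheaves of class $c^r_n$.

\begin{lemma}\label{basic}Let $n\geq r$.
\begin{enumerate}
\item $\fW(n)$ is smooth and irreducible of dimension $2rn-r^2$.
\item $H^0(\fW(n),\lambda(D))$ and $H^1(\fW(n),\lambda(D))$ do not depend on $H$.
\item The sheaves which are not $\mu$-stable have codimension $\geq1$, and codimension $\geq2$ if $n>r$.
\item Let $l\geq1$. The sheaves for which $E^{\vee\vee}/E$ has length $l$ have codimension $\geq(r-1)l$. Those for which it has length $l$ along a given curve have codimension $\geq rl$. Those which are not locally free at a given point have codimension $\geq r+1$.
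\item For general $H$, $R\Gamma(\fW(n),\lambda(D))=R\Gamma(W(r,0,n),\lambda(D))$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $K.H<0$, $\Ext^2$ vanishes between $\mu$-semistable sheaves of equal slope. So their stacks are smooth of the expected dimension. Moreover, the sheaves with a filtration whose successive factors $G_1,G_2,\dots$ are $\mu$-semistable of slope 0 and of given classes have codimension at least $-\sum_{i<j}\chi(G_i,G_j)$.

Suppose that $E\in\fW(n)$ has a saturated subsheaf $E'$ with $c_1(E')=\xi\neq0$ and $\xi.H=0$. The groups $H^0$ and $H^2$ of $\mo_X(\pm\xi)$ vanish, so $\xi^2\leq-2$ by Riemann--Roch. Replace $E'$ repeatedly by the kernel of a nonzero map to $\mo_X$, and $E/E'$ by the cokernel of a nonzero section. This gives a filtration with factors $G_1,G_2,G_3$, where $G_2$ may be zero, such that
\[c_1(G_1)=-c_1(G_3)=\xi,\qquad\Hom(G_1,\mo_X)=H^0(G_3)=0,\]
and $[G_2]=a[\mo_X]-b[\mo_x]$ with $a,b\geq0$. Then $\chi(G_1,\mo_X)\leq0$ and $\chi(G_3)\leq0$. Therefore $\chi(G_1,G_2)\leq0$ and $\chi(G_2,G_3)\leq0$. With $r_i=\rk G_i$ we also have
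\[\chi(G_1,G_3)=r_1\chi(G_3)+r_3\chi(G_1,\mo_X)-r_1r_3+\xi^2\leq-3.\]
So such sheaves $E$ have codimension $\geq3$.

The segment between two admissible polarizations meets finitely many walls, and at each of them $\fW(n)$ changes only along the locus just described. This proves (2), and it reduces irreducibility to the case of one polarization. If $X\neq\p^2$, choose a ruling with fiber $f$ and an admissible $H$ with $(K+f).H<0$. Then $\fW(n)$ is open in the irreducible stack of prioritary sheaves \cite{Wa}. For $\p^2$ use \cite{HiL}. This proves (1).

If $E'\subset E$ and $E''=E/E'$ are $\mu$-semistable of classes $c^{r'}_{n'}$ and $c^{r''}_{n''}$, then $n',n''\geq0$ and
\begin{equation}\label{ssc}
-\chi(E',E'')=r'n''+r''n'-r'r''\geq\min(r',r'')\,(n-\max(r',r'')).
\end{equation}
This gives (3). For general $H$, the Gieseker Harder--Narasimhan factors of a sheaf in $\fW(n)$ have $c_1=0$. So (5) follows from Lemma \ref{quant}, (\ref{weights}) and (\ref{ssc}).

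Finally, removing singularities of length $l$ lowers the dimension of the moduli stack by $2rl$. The punctual Quot scheme of length $l$ has dimension $rl-1$ by \cite{ElL}. This gives (4).
\end{proof}

We write $\sS_n(D)=\sS_n(X,D)=H^0(\fW(n),\lambda(D))$. The source of $SD_n$ is $\sS_n(L)^\vee$.

\section{Main result on $SD_n$.}
\subsection{On the theta section over Quot schemes.}\label{ssquot}
Let $V$ be a torsion-free sheaf of class $c^r_n+u_L$. Let $Q_V$ be the derived Quot scheme of exact sequences
\[0\to E\to V\to F\to0,\qquad [F]=u_L.\]
It is projective, and its tangent complex is $\RHom(E,F)$. Thus it is quasi-smooth of virtual dimension 0, although its actual dimension may be large. In this subsection we abbreviate $\lambda=\lambda(L)$ and $\Theta=\Theta^r(n)$.

\begin{lemma}\label{bez}
The pull-back of $\theta$ to $Q_V\times Q_V$ induces an isomorphism
\[R\Gamma(Q_V,\lambda)^\vee\xrightarrow{\cong}R\Gamma(Q_V,\Theta).\]
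\end{lemma}
\begin{proof}
Put $Q=Q_V$. On $Q\times Q$ consider $\mk=\RHom(E_1,F_2)$, where the indices refer to the two factors. The composite $E_1\to V\to F_2$ is a section of $\mk$. Its derived zero locus parametrizes maps $E_1\to E_2$ over $V$. On each fiber such a map is an injection between sheaves of the same class, so it is an isomorphism. Hence the derived zero locus is the diagonal $\Delta:Q\to Q\times Q$.

Consider the universal situation
\[Y=\{(d,v)\in\operatorname{Mat}_{k\times k}\times\mathbb{C}^k\mid dv=0\},\qquad i:Z=\{v=0\}\hookrightarrow Y.\]
The scheme $Y$ is a complete intersection of dimension $k^2$, and $Z$ is smooth of the same dimension. Therefore $i^!\mo_Y$ is the annihilator of the ideal $(v)$, placed in degree 0. This annihilator is generated by $\det d$, and it is free of rank one over $\mo_Z$ \cite[Corollary 2.3.10]{BH}. So multiplication by $\det d$ factors as $\mo_Y\to i_*\mo_Z\to\mo_Y$, and the second map is adjoint to an isomorphism $\mo_Z\cong i^!\mo_Y$. Up to the character of $\det d$, these maps are equivariant for $G=GL_k\times GL_k$.

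Write $\mk$ as a map of vector bundles of rank $k$. Together with its section, it defines $g:Q\times Q\to[Y/G]$. We have $g^*\det d=\theta$, and $\Delta$ is the base change of $i$. The restriction $Q\to[Z/G]$ of $g$ is quasi-smooth, since $Q$ is quasi-smooth and $Z$ is smooth. Hence $g$ is quasi-smooth, and so of finite Tor-dimension, near the diagonal. Such a base change commutes with $i^!$. We conclude that $\theta$ factors as
\[\mo_{Q\times Q}\to\Delta_*\mo_Q\xrightarrow{\ \phi\ }\lambda\boxtimes\Theta,\]
where $\phi$ is adjoint to an isomorphism $\mo_Q\cong\Delta^!(\lambda\boxtimes\Theta)$.

The dualizing complex $\omega$ of $Q$ is invertible, and $\Delta^!(\mo_Q\boxtimes\omega)=\mo_Q$. Twisting the counit of this identification gives a map
\[\delta:\Delta_*\mo_Q\to\lambda\boxtimes(\lambda^{-1}\otimes\omega).\]
Under Serre duality the section $\delta(1)$ is the identity of $R\Gamma(Q,\lambda)$. Now $\Delta^!(\lambda\boxtimes\Theta)=\lambda\otimes\Theta\otimes\omega^{-1}$. So the adjoint of $\phi$ is an isomorphism $\alpha:\lambda^{-1}\otimes\omega\cong\Theta$ with $\phi=(1\boxtimes\alpha)\circ\delta$. Thus the map induced by $\theta$ is Serre duality followed by $\alpha$.
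\end{proof}

To use the lemma we must be able to restrict sections from the moduli spaces to $Q_V$, where $E$ and $F$ may be unstable. Fix an admissible $H$. Let $\fX$ and $\fV$ be the derived stacks of torsion-free sheaves with $\mu_{max}\leq L.H$, of classes $c^r_n$ and $c^r_n+u_L$ respectively. Both are of finite type, and $\fW(n)\subset\fX$. Let $\fM\supset\fM^{int}$ be an integral open substack of the stack of semistable sheaves of class $u_L$.

\begin{cond}[\textbf{CW}]
The restriction $R\Gamma(\fX,\lambda)\to R\Gamma(\fW(n),\lambda)$ is an isomorphism.
\end{cond}

\begin{cond}[\textbf{CM}]
The derived stack of sheaves of class $u_L$ has an open substack $\fY\supset\fM$ of finite type such that
\begin{enumerate}
\item $\fY$ contains all quotients of class $u_L$ of sheaves in $\fV$;
\item $H^i(\fY,\Theta)=0$ for $i<0$, and $H^0(\fY,\Theta)\to H^0(\fM,\Theta)$ is an isomorphism.
\end{enumerate}
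\end{cond}

\begin{prop}\label{inverse}
If \textbf{CW} and \textbf{CM} hold, then $SD_n:\sS_n(L)^\vee\to H^0(\fM,\Theta)$ is an isomorphism.
\end{prop}
\begin{proof}
Put $\sS=\sS_n(L)$ and $\sT=H^0(\fM,\Theta)$. Neither $R\Gamma(\fX,\lambda)$ nor $R\Gamma(\fY,\Theta)$ has cohomology in negative degrees. By the K\"unneth formula, the section $\theta$ on $\fX\times\fY$ is therefore a finite sum
\[\theta=\sum_js_j\otimes t_j\in\sS\otimes\sT.\]

\emph{Step 1: the pairing.} For $V\in\fV$ we have maps $Q_V\to\fX$ and $Q_V\to\fY$. The isomorphism of Lemma \ref{bez} is given by the restriction of $\sum s_j\otimes t_j$, so it factors through a vector space in degree 0. Hence $R\Gamma(Q_V,\lambda)$ and $R\Gamma(Q_V,\Theta)$ are concentrated in degree 0, and $\theta$ restricts to a nondegenerate tensor in $H^0(Q_V,\lambda)\otimes H^0(Q_V,\Theta)$. Pull its inverse back to a bilinear form $\langle\ ,\ \rangle_V$ on $\sS\times\sT$. By construction, for all $s\in\sS$ and $t\in\sT$, the sections
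\begin{equation}\label{interp}
s-\sum_j\langle s,t_j\rangle_V\,s_j\qquad\text{and}\qquad t-\sum_j\langle s_j,t\rangle_V\,t_j
\end{equation}
vanish on $Q_V$.

\emph{Step 2: the pairing is locally constant in $V$.} Take a family of sheaves in $\fV$ over a reduced scheme of finite type. The relative derived Quot scheme is proper and quasi-smooth over the base. So the direct images of $\lambda$ and $\Theta$ are perfect and commute with base change. By Step 1 they are vector bundles, and $\theta$ puts them in duality. Hence $\langle s,t\rangle_V$ is a regular function of $V$.

Each $V\in\fV$ degenerates isotrivially within $\fV$ to the direct sum of its Gieseker Harder--Narasimhan factors, and the function takes the same value there. On the direct sums of a fixed type it descends to a product of projective moduli spaces, so it takes finitely many values. There are finitely many types. Thus $\langle s,t\rangle_V$ is constant in every connected family.

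\emph{Step 3: one connected family suffices.} Let $E\in\fW(n)$ be locally free. Let $F$ be a line bundle with $\chi(F)=0$ on a smooth curve $C\in|L|$. Then
\[\chi(C,F^{-1}\otimes E(C)|_C)=-rK.L>0,\]
so there is an injection $F\to E(C)|_C$. The preimage $V\subset E(C)$ of $F$ belongs to $\fV$, and $V/E=F$. The pairs $(E,F)$ form an irreducible family. The injections up to scalars form a proper family over it, whose fibers are nonempty projective spaces. So these sheaves $V$ form a connected family, and by Step 2 they all give the same form $\langle\ ,\ \rangle$.

For this form, the sections (\ref{interp}) vanish at every locally free $E$ and at every line bundle $F$ on a smooth curve. These are dense in the reduced stacks $\fW(n)$ and $\fM$. So both sections are zero, which says that $\langle\ ,\ \rangle$ is a two-sided inverse of $SD_n$.
\end{proof}

\begin{rem}
The section $\theta$ vanishes at every point of $Q_V\times Q_V$ off the diagonal. So if $Q_V$ is finite and reduced, then $\langle\ ,\ \rangle_V$ is given by (\ref{residue}).
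\end{rem}

\subsection{On the conditions \textbf{CW} and \textbf{CM}.}\label{sscond}

\begin{lemma}\label{cw}
(1) For a fixed admissible $H$, \textbf{CW} holds for all $n\gg0$.

(2) If $r=2$, then for every $n\geq2$, \textbf{CW} holds for some admissible $H$.
\end{lemma}
\begin{proof}
The complement of $\fW(n)$ in $\fX$ is a finite union of Harder--Narasimhan strata. For $E$ in this complement, let $E_1$ be its maximal $\mu$-destabilizing subsheaf. This is a step of its Gieseker filtration. By Lemma \ref{quant} and (\ref{weights}) it suffices to prove that
\[j:=\chi(E_1,E/E_1)-c_1(E_1).L<0.\]

(1) Let $E_1,E_2,\dots$ be the Harder--Narasimhan factors for the slope. Put $r_i=\rk E_i$, $\nu_i=c_1(E_i)/r_i$, $\delta_i=\nu_i-\nu_1$ and $\Delta_i=\nu_i^2/2-ch_2(E_i)/r_i$. Bogomolov's inequality says that $\Delta_i\geq0$. Since $\sum r_i\nu_i=0$, Riemann--Roch gives
\[j=\sum_{i>1}r_1r_i\Big(1+\frac{\delta_i.(\delta_i-K)}2+\frac{\delta_i.L}r-\Delta_1-\Delta_i\Big).\]
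We have $|\delta_i.H|\leq rL.H$. By the Hodge index theorem, the quadratic expression in $\delta_i$ is bounded above on this region and tends to $-\infty$ at infinity. So if $j\geq0$, then all $\delta_i$ and $\Delta_i$ are bounded independently of $n$. Then the $\nu_i$ are bounded, and so is $n=\sum r_i(\Delta_i-\nu_i^2/2)$.

(2) Take $H=L+\epsilon H_0$ with $H_0$ ample, and put $\xi=c_1(E_1)$. Then $\xi^2\geq-n$ and $0<\xi.H\leq L.H$. Since $L^2>0$, only finitely many classes satisfy these inequalities for some $\epsilon\in[0,1]$. So for small $\epsilon>0$, the polarization $H$ is admissible and $0\leq\xi.L\leq L^2$. Riemann--Roch gives
\[j=\xi.(\xi+K)-\xi.L+1-n.\]
Let $C\in|L|$ be smooth of genus $g$. Both $-\xi$ and $K+\xi-L$ have negative $H$-degree. Hence
\[1+\tfrac12\,\xi.(\xi+K)=\chi(K+\xi)\leq h^0(K+\xi)\leq h^0(C,(K+\xi)|_C).\]
The degree of $(K+\xi)|_C$ is at most $2g-2$, and it is less than $\xi.L$. By Clifford's theorem the last term is at most $1+\xi.L/2$. Thus $j\leq1-n<0$.
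\end{proof}

We now state the positivity condition of the main theorem.

\begin{cond}[\textbf{CP}]
The class $L$ satisfies $(\bigstar)$, and moreover:
\begin{enumerate}
\item $L'.L''\geq2$ whenever $L=L'+L''$ with $L',L''$ effective and nonzero;
\item on the blow-up $X_2$ of $X$ at some two distinct points $x_1,x_2$, with exceptional curves $e_1,e_2$, the class
\[A_2=L-rK-(r+1)(e_1+e_2)\]
is admissible, that is, ample with $K_{X_2}.A_2<0$.
\end{enumerate}
\end{cond}

\begin{lemma}\label{cm}
\textbf{CM} holds for all $n\geq r$ and all admissible $H$ in each of the following cases.
\begin{enumerate}
\item \textbf{CP} holds and $\fM=\fM^{int}$.
\item $\fM$ is the stack of all semistable sheaves of class $u_L$, and it is irreducible.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\fY_b$ be the open substack of sheaves of class $u_L$ all of whose subsheaves have $\chi\leq b$. It is of finite type. Choose $b\geq0$ so large that $\fY_b$ contains the quotients of class $u_L$ of all sheaves in $\fV$.

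We begin with (2). Here $\fM$ has the expected dimension and is generically smooth, so it is an ordinary reduced stack. Take $\fY=\fY_b$. It is a union of Harder--Narasimhan strata, where 0-dimensional sheaves have infinite slope. The first step $F'\subset F$ of an unstable sheaf has $\chi(F')>0$. Also $-\chi(F',F/F')=L'.L''$, where $L=L'+L''$ with $L',L''$ effective or zero. This number is non-negative. Otherwise, as $L$ is nef, both $L'$ and $L''$ would have positive square, which forces $L'.L''>0$. So Lemma \ref{quant} gives $R\Gamma(\fY,\Theta^r(n))=R\Gamma(\fM,\Theta^r(n))$.

For (1), let $\fY\subset\fY_b$ be the open substack of sheaves generated by at most $r$ elements at each generic point of their support. It still contains the required quotients. Membership in $\fY$ depends only on the pure quotient of $F$. So Lemma \ref{quant} applies to the maximal 0-dimensional subsheaf, and we may replace $\fY$ by its substack $\fY^{p}$ of pure sheaves. We claim that
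\begin{equation}\label{codim}
\dim(\fY^p\setminus\fM^{int})\leq L^2-2.
\end{equation}
Granting this, $\fY^p$ is an ordinary local complete intersection stack. Sections then extend from $\fM^{int}$ to $\fY^p$, and \textbf{CM} follows.

Let $F\in\fY^p$ have non-integral support $\sum m_iC_i$, with the $C_i$ integral and distinct. At the generic point of $C_i$, filter $F$ by the kernels of the powers of the equation of $C_i$. Let $r_{i1}\geq r_{i2}\geq\cdots$ be the ranks of the factors, and put $q_i=\sum_jr_{ij}^2$. Then $\sum_jr_{ij}=m_i$ and $r_{i1}\leq r$, so
\[m_i\leq q_i\leq rm_i.\]
By Yuan's estimate \cite[Theorem 4.1]{Y4}, the stack of pure sheaves with support $m_iC_i$, with these ranks and with fixed Euler characteristic, has dimension at most $(m_i^2C_i^2+q_iK.C_i)/2$. The sheaf $F$ is an iterated extension of such sheaves. Between two of them with $i\neq j$, the groups $\Hom$ and $\Ext^2$ vanish and $\Ext^1$ has dimension $m_im_jC_i.C_j$. Letting the $C_i$ move, we find that the sheaves of this type form a locus of dimension at most
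\[L^2-\frac12\sum_i\tau_i,\qquad\tau_i=m_iL.C_i-q_iK.C_i-2\dim|C_i|.\]

If $K.C_i<0$, then $2\dim|C_i|=C_i^2-K.C_i$. So by \textbf{CP}-(1),
\[\tau_i\geq C_i.(L-C_i)+m_i-1\geq m_i+1.\]

If $K.C_i\geq0$, we show that $\tau_i\geq1$. By \textbf{CP}-(2), the class $A=L-rK$ is ample and $K.A\leq-(2r+3)$. Put $a=A.C_i$. Then $\tau_i\geq a-2\dim|C_i|$, which settles the case $\dim|C_i|=0$. Otherwise some member of $|C_i|$ passes through $x_1$, and the ampleness of $A_2$ gives $a\geq r+2\geq4$. Also
\[A^2-a\geq A^2-A.L=-rK.A\geq14.\]
Clifford's theorem on the integral Gorenstein curve $C_i$ gives $2\dim|C_i|\leq C_i^2+2$. By the Hodge index theorem,
\[\tau_i\geq a-\frac{a^2}{A^2}-2=\frac{a(A^2-a)}{a+(A^2-a)}-2\geq\frac{4\cdot14}{18}-2>1.\]

Since $K.L<0$, some component has $K.C_i<0$. Either it is multiple or there is another component. In both cases $\sum\tau_i\geq3$, which proves (\ref{codim}).
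\end{proof}

\subsection{On the maps $\rho_x$.}\label{ssrho}
Let $x\in X$ and $n\geq r$. Let $\fH_x$ be the stack of pairs consisting of a sheaf $E\in\fW(n)$, locally free at $x$, and a 1-dimensional quotient of its fiber at $x$. By Lemma \ref{basic}, it is a projective bundle over an open substack of $\fW(n)$ whose complement has codimension $\geq2$. The kernel $E'$ of $E\to\mo_x$ defines a map $\fH_x\to\fW(n+1)$. The two pull-backs of $\lambda(D)$ to $\fH_x$ agree, because $u_D$ has rank 0. So we get a linear map
\[\rho_x:\sS_{n+1}(D)\to\sS_n(D),\qquad(\rho_xs)(E)=s(E').\]
The maps $\rho_x$ and $\rho_y$ commute for $x\neq y$.

For pure $F$, the determinant section of $\RHom(\mo_x,F)[1]$ is the equation of the support of $F$ evaluated at $x$. It is a section $\ell_x$ of $\pi^*\mo(1)$. By multiplicativity of determinants, $\theta(E',F)=\theta(E,F)\,\ell_x(F)$. Therefore
\begin{equation}\label{hecke}
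SD_{n+1}\circ\rho_x^\vee=\ell_x\cdot SD_n.
\end{equation}

\begin{lemma}\label{vanish}
If $D-rK$ is admissible and $n>r$, then $H^1(\fW(n),\lambda(D))=0$.
\end{lemma}
\begin{proof}
Put $A=D-rK$. By Lemma \ref{basic} we may work on $W=W(r,0,n)$ for a general polarization close to $A$. This is a good quotient of a smooth variety, so it has rational singularities \cite{Bou}. The complement of its stable locus has codimension $\geq2$ by Lemma \ref{basic}(3). On the stable locus, (\ref{split}) and Serre duality give
\[\omega_W=\det\RHom(E,E)=\det\RHom(E,\,c^r_n\otimes K-c^r_n)^{-1}=\lambda(rK).\]
So $\omega_W=\lambda(rK)$ on all of $W$, and $\lambda(D)=\omega_W\otimes\lambda(A)$.

All sheaves in $W$ are $\mu$-semistable for $A$. Hence $\lambda(A)$ is semiample, and the associated morphism to the Donaldson--Uhlenbeck space separates the vector bundles which are $\mu$-stable for $A$ \cite[\S8.2]{HuL}. These are dense by Lemma \ref{basic}, so $\lambda(A)$ is nef and big. The Kawamata--Viehweg theorem now applies.
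\end{proof}

\begin{lemma}\label{blowup}
Let $\sigma:\widetilde X\to X$ be the blow-up at $x$, with exceptional curve $e$. Suppose that $D-rK-(r+1)e$ is admissible on $\widetilde X$. Then for every $n\geq r$ there is an exact sequence
\[0\to\sS_{n+1}(\widetilde X,D-e)\to\sS_{n+1}(X,D)\xrightarrow{\rho_x}\sS_n(X,D)\to0.\]
The first map commutes with $\rho_y$ for $y\neq x$.
\end{lemma}
\begin{proof}
Let $\widetilde\fW$ be the stack $\fW(n+1)$ of $\widetilde X$ for the polarization $\sigma^*H-\epsilon e$, with $\epsilon>0$ small. Its members are $\mu$-semistable for $\sigma^*H$, and it contains all sheaves of its class which are $\mu$-stable for $\sigma^*H$. Restriction to $e$ is a smooth morphism on $\widetilde\fW$, since $\Ext^2(G,G(-e))=0$ for $G\in\widetilde\fW$. Let $\fU\subset\widetilde\fW$ be the open substack of sheaves $G$ of the following three kinds:
\begin{enumerate}
\item[(a)] $G|_e\cong\mo_e^r$, so that $G=\sigma^*E$ with $E$ locally free at $x$;
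\item[(b)] $G|_e\cong\mo_e(1)\oplus\mo_e^{r-2}\oplus\mo_e(-1)$;
\item[(c)] $G=\ker(\sigma^*E\twoheadrightarrow\mo_p)$ with $p\in e$ and $E$ locally free at $x$.
\end{enumerate}
All other splitting types on $\p^1$ have codimension $\geq3$. By the count in Lemma \ref{basic}(4), singularities of length $\geq2$ along $e$ have codimension $\geq2r$. By the same count, those of length 1 whose hull is nontrivial on $e$ have codimension $\geq r+1$. So the complement of $\fU$ has codimension $\geq3$, and $\fU$ computes $H^0$ and $H^1$ of line bundles on $\widetilde\fW$.

The determinant of $\RHom(G,\mo_e(-1))$ is a section of $\lambda(e)$. Its zero divisor $J\subset\fU$ consists of the kinds (b) and (c). The section has a simple zero along (b), by smoothness of the restriction map, and (c) has codimension $\geq2$. So $J$ is reduced. Lemma \ref{vanish} on $\widetilde X$ gives $H^1(\fU,\lambda(D-e))=0$. Hence we have an exact sequence
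\begin{equation}\label{jseq}
0\to\sS_{n+1}(\widetilde X,D-e)\to H^0(\fU,\lambda(D))\to H^0(J,\lambda(D))\to0.
\end{equation}

For $G\in\fU$ we have $H^1(G|_e(k))=0$ for $k\geq0$, so $R^1\sigma_*G=0$. Thus $\sigma_*$ is a morphism $\fU\to\fW(n+1)$. It preserves $\lambda(D)$, by duality for $\sigma$ and because $D.e=0$. On $\fU\setminus J$ it is an open immersion, whose image contains all $\mu$-stable sheaves which are locally free at $x$. Since $n+1>r$, Lemma \ref{basic} shows that pull-back identifies $\sS_{n+1}(X,D)$ with $H^0(\fU,\lambda(D))$.

For $G\in J$, the sheaf $\sigma_*G$ is the kernel of a surjection $E\to\mo_x$ with $E$ locally free at $x$. This is clear for (c). For (b), let $G\subset G_1\subset G(e)$ be the elementary transform along the summand $\mo_e(1)$. Then $G_1/G=\mo_e$ and $G_1|_e\cong\mo_e^{r-1}\oplus\mo_e(-1)$. The kernel of $G_1\to\mo_e(-1)$ is trivial on $e$, so it has the form $\sigma^*E$. Then $\sigma_*G_1=E$ and $E/\sigma_*G=\mo_x$.

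In particular $\Ext^1(\mo_x,\sigma_*G)$ is 1-dimensional along the reduced stack $J$. The universal extension lifts $\sigma_*|_J$ to a map $J\to\fH_x$. This map is dominant, because the sheaves of kind (c) cover all pairs with $E$ $\mu$-stable. So $\sS_n(X,D)$ injects into $H^0(J,\lambda(D))$, and the surjection in (\ref{jseq}) is $\rho_x$ followed by this injection. The exact sequence follows. The last assertion holds because a modification at $y$ commutes with $\sigma^*$ and does not change $G$ near $e$.
\end{proof}

\begin{theorem}\label{main}
Assume \textbf{CP}. Then for every $n\geq r$ the maps
\[\sS_n(L)^\vee\xrightarrow{SD_n}H^0(M^{main}(L,0),\Theta^r(n))\to H^0(M^{int}(L,0),\Theta^r(n))\]
are isomorphisms.
\end{theorem}
\begin{proof}
The second map is injective, so it suffices to treat the composite. Write $\sS_n=\sS_n(L)$ and $\sT_n=H^0(\fM^{int},\Theta^r(n))$. For $n\gg0$ the map $SD_n:\sS_n^\vee\to\sT_n$ is an isomorphism, by Proposition \ref{inverse} and Lemmas \ref{cw}(1) and \ref{cm}(1). We argue by descending induction. Let $n\geq r$, and suppose that $SD_{n+1}$ and $SD_{n+2}$ are isomorphisms.

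Ampleness is an open condition, so we may assume that $x_1$ and $x_2$ are not base points of $|L|$. Put $\rho_i=\rho_{x_i}$ and $\ell_i=\ell_{x_i}$. Let $X_1$ be the blow-up at $x_1$. The class $L-rK-(r+1)e_1$ is admissible on $X_1$, because $A_2$ is admissible on $X_2$. So Lemma \ref{blowup} applies both to $(X,L,x_1)$ and to $(X_1,L-e_1,x_2)$. The first application shows that $\rho_1:\sS_{k+1}\to\sS_k$ is surjective for all $k\geq r$. The second shows that
\[\rho_2:\ker(\rho_1|_{\sS_{n+2}})\to\ker(\rho_1|_{\sS_{n+1}})\]
is surjective. It follows that
\begin{equation}\label{koszul}
\sS_{n+2}\xrightarrow{(\rho_2,\rho_1)}\sS_{n+1}\oplus\sS_{n+1}\xrightarrow{\rho_1-\rho_2}\sS_n\to0
\end{equation}
is exact. Indeed, let $\rho_1a=\rho_2b$ and choose $s$ with $\rho_1s=b$. Then $a-\rho_2s$ lies in $\ker\rho_1$, so it equals $\rho_2s'$ with $\rho_1s'=0$. The element $s+s'$ maps to $(a,b)$.

By (\ref{hecke}), $SD_n$ is injective, since $\rho_1^\vee$ and $SD_{n+1}$ are. Now dualize (\ref{koszul}) and use (\ref{hecke}) again. This identifies $\sS_n^\vee$ with the kernel of
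\[\sT_{n+1}\oplus\sT_{n+1}\to\sT_{n+2},\qquad(t,t')\mapsto\ell_2t+\ell_1t'.\]
The map $t\mapsto(\ell_1t,-\ell_2t)$ embeds $\sT_n$ in this kernel. So $\dim\sT_n\leq\dim\sS_n$, and $SD_n$ is an isomorphism.
\end{proof}

\subsection{Applications.}\label{ssapp}

\begin{coro}\label{fujita}
Let $B$ be an ample divisor on $X$ with $K.B<0$, and let $L=rK+mB$ with $m\geq3r+3$. Then \textbf{CP} holds, and hence so does the conclusion of Theorem \ref{main}.
\end{coro}
\begin{proof}
By the cone theorem $K+3B$ is nef. So $L=r(K+3B)+(m-3r)B$ is ample and has degree at least 3 on every curve. Likewise $L-K-6B$ is nef, so $L$ is very ample by Reider's theorem.

Next, $K.(K+3B)\leq0$. This is clear if $K^2\leq0$. If $K^2>0$, it follows from $K^2\leq9$ and $(K.B)^2\geq K^2B^2\geq K^2$. Thus $K.L<0$, and $(\bigstar)$ holds.

If $L=L'+L''$ with $L',L''$ effective and nonzero, then the Hodge index theorem gives
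\[L'.L''\geq\frac{(L.L')(L.L'')}{L.L'+L.L''}\geq\frac32.\]
This proves \textbf{CP}-(1).

By a theorem of Ein and Lazarsfeld \cite{EL}, the Seshadri constant of $B$ is at least 1 at a very general point. So for very general $x_1,x_2$ the classes $B-e_i$ are nef, and
\[A_2=(m-2r-2)B+(r+1)(B-e_1)+(r+1)(B-e_2)\]
is ample by Nakai's criterion. Finally $K_{X_2}.A_2=mK.B+2r+2<0$.
\end{proof}

\begin{coro}\label{plane}
Let $X=\p^2$ and $L=\mo_{\p^2}(d)$ with $d\geq1$. Then (\ref{sd}) is an isomorphism for all $n\geq r\geq2$.
\end{coro}
\begin{proof}
The space $M(L,0)$ is integral \cite{LP}. For $d\geq3$, \textbf{CP}-(1) is clear, and \textbf{CP}-(2) holds because $d+3r>2r+2$. The cases $d\leq2$ are in \cite{Y2}.
\end{proof}

\begin{coro}\label{two}
Let $r=2$ and let $L$ satisfy $(\bigstar)$. If the stack of semistable sheaves of class $u_L$ is irreducible, then (\ref{sd}) is an isomorphism for every $n\geq2$. Its inverse is the pairing constructed in Proposition \ref{inverse}.
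\end{coro}
\begin{proof}
Combine Proposition \ref{inverse} with Lemmas \ref{cw}(2) and \ref{cm}(2).
\end{proof}

\begin{rem}
Every component of the stack of semistable sheaves of class $u_L$ has dimension at least $L^2$. So the stack is irreducible as soon as the sheaves with non-integral support form a locus of smaller dimension. By \cite[Corollary 1.3]{Y4} this is the case when $-K$ is nef. By the estimates in \cite[\S3.3]{Y1} it is also the case for every ample class $aG+bF$ with $a,b\geq2$ on a Hirzebruch surface, where $G$ is the minimal section and $F$ the fiber. For these classes Corollary \ref{two} extends the theorem of \cite{Y1} from $n=2$ to all $n$, and it includes the ample classes on $\Sigma_1$ left out there.
\end{rem}

\begin{thebibliography}{HuL}
\bibitem[Abe]{Abe} T. Abe, \emph{Deformation of rank 2 quasi-bundles and some strange dualities for rational surfaces}, Duke Math. J. 155 (2010).
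\bibitem[AIK]{AIK} A. Altman, A. Iarrobino, S. Kleiman, \emph{Irreducibility of the compactified Jacobian}, in: Real and complex singularities (Oslo, 1976).
\bibitem[Bel]{Bel} P. Belkale, \emph{The strange duality conjecture for generic curves}, J. Amer. Math. Soc. 21 (2008).
\bibitem[BGJ]{BGJ} A. Bertram, T. Goller, D. Johnson, \emph{Le Potier's strange duality, quot schemes, and multiple point formulas for del Pezzo surfaces}, arXiv:1610.04185.
\bibitem[Bou]{Bou} J.-F. Boutot, \emph{Singularit\'es rationnelles et quotients par les groupes r\'eductifs}, Invent. Math. 88 (1987).
\bibitem[BH]{BH} W. Bruns, J. Herzog, \emph{Cohen--Macaulay rings}, Cambridge University Press.
\bibitem[Da]{Da} G. Danila, \emph{R\'esultats sur la conjecture de dualit\'e \'etrange sur le plan projectif}, Bull. Soc. Math. France 130 (2002).
\bibitem[EL]{EL} L. Ein, R. Lazarsfeld, \emph{Seshadri constants on smooth surfaces}, Ast\'erisque 218 (1993).
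\bibitem[ElL]{ElL} G. Ellingsrud, M. Lehn, \emph{Irreducibility of the punctual quotient scheme of a surface}, Ark. Mat. 37 (1999).
\bibitem[GR]{GR} D. Gaitsgory, N. Rozenblyum, \emph{A study in derived algebraic geometry}, Amer. Math. Soc., 2017.
\bibitem[GL]{GL} T. Goller, Y. Lin, \emph{Rank-one sheaves and stable pairs on surfaces}, arXiv:1907.05180.
\bibitem[GY]{GY} L. G\"ottsche, Y. Yuan, \emph{Generating functions for K-theoretic Donaldson invariants and Le Potier's strange duality}, arXiv:1512.06648.
\bibitem[HL1]{HL1} D. Halpern-Leistner, \emph{Derived $\Theta$-stratifications and the $D$-equivalence conjecture}, arXiv:2010.01127.
\bibitem[HL2]{HL2} D. Halpern-Leistner, \emph{The equivariant Verlinde formula on the moduli of Higgs bundles}, arXiv:1608.01754.
\bibitem[HiL]{HiL} A. Hirschowitz, Y. Laszlo, \emph{Fibr\'es g\'en\'eriques sur le plan projectif}, Math. Ann. 297 (1993).
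\bibitem[HuL]{HuL} D. Huybrechts, M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.
\bibitem[LP]{LP} J. Le Potier, \emph{Faisceaux semi-stables de dimension 1 sur le plan projectif}, Rev. Roumaine Math. Pures Appl. 38 (1993).
\bibitem[MO]{MO} A. Marian, D. Oprea, \emph{The level-rank duality for non-abelian theta functions}, Invent. Math. 168 (2007).
\bibitem[Ni]{Ni} N. Nitsure, \emph{Schematic Harder--Narasimhan stratification}, Internat. J. Math. 22 (2011).
\bibitem[SS]{SS} G. Scheja, U. Storch, \emph{\"Uber Spurfunktionen bei vollst\"andigen Durchschnitten}, J. Reine Angew. Math. 278/279 (1975).
\bibitem[STV]{STV} T. Sch\"urg, B. To\"en, G. Vezzosi, \emph{Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes}, J. Reine Angew. Math. 702 (2015).
\bibitem[Wa]{Wa} C. Walter, \emph{Irreducibility of moduli spaces of vector bundles on birationally ruled surfaces}, in: Algebraic geometry (Catania, 1993/Barcelona, 1994), Dekker, 1998.
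\bibitem[Y1]{Y1} Y. Yuan, \emph{Strange duality on rational surfaces}, arXiv:1604.05509.
\bibitem[Y2]{Y2} Y. Yuan, \emph{Strange duality on rational surfaces II: higher rank cases}, arXiv:1703.06665.
\bibitem[Y3]{Y3} Y. Yuan, \emph{Strange duality on $\p^2$ via quiver representations}, arXiv:1807.09172.
\bibitem[Y4]{Y4} Y. Yuan, \emph{Sheaves on non-reduced curves in a projective surface}, arXiv:2111.10071.
\end{thebibliography}

\end{document}
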